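\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Rm}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cqfd}{\hfill\rule{2mm}{2mm}\medbreak}
\def\ep{\varepsilon}
\def\Om{\Omega}
\def\om{\omega}
\def\al{\alpha}
\def\p{\partial}
\def\w{\wedge}
\begin{document}
\title{The Singular Set of Almost Complex Integral Currents of Any Dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}: {\it The singular set of a positive integral $2k$-cycle in an almost complex manifold is shown to be locally a finite union of supports of such cycles of smaller dimension. It therefore has locally finite $(2k-2)$-measure and is stratified by almost complex submanifolds. The almost complex structure need only be Lipschitz, and no weaker H\"older condition suffices. The proof goes through an almost complex version of Siu's theorem on Lelong numbers. This also gives the codimension four bound conjectured by Rivi\`ere and Tian for weakly holomorphic maps.}

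\section{Introduction}

Let $J$ be a locally Lipschitz almost complex structure on a smooth manifold $M^{2n}$. We write a $2k$-current of locally finite mass as $T=\xi\|T\|$. We call $T$ {\it positive} if, $\|T\|$-almost everywhere, $\xi$ is a nonnegative combination of $J$-invariant $2k$-planes with their complex orientation. An {\it almost complex integral cycle} is a current $C$ with three properties:
\begin{itemize}
\item[i)] {\it rectifiability:} $C$ is locally integer rectifiable;
\item[ii)] {\it closedness:} $\p C=0$;
\item[iii)] {\it positivity:} $C$ is positive.
\end{itemize}
For integrable $J$, King \cite{Ki} showed that $C$ is a locally finite sum of analytic varieties. Rivi\`ere and Tian \cite{RT2} asked whether, for general $J$, the cycle $C$ is still given by a $J$-holomorphic submanifold outside a closed set of locally finite $\cH^{2k-2}$ measure. They proved this for $k=1$ when $J$ is smooth and locally compatible with a symplectic form. (Condition iii) enters their work through the calibration.) One of their motivations was the conjecture that the singular set of a weakly $J$-holomorphic map has locally finite $\cH^{2n-4}$ measure.

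We say that a closed set $A\subset M$ is {\it $J$-analytic of dimension at most $q$} if it is locally a finite union of supports of almost complex integral cycles of real dimensions at most $2q$. For integrable $J$ this is the usual notion. We answer the question in all dimensions, in the following stronger form.

\begin{Th}\label{th1}
Let $C$ be an almost complex integral cycle of dimension $2k\ge2$ in $(M,J)$. Its singular set is $J$-analytic of dimension at most $k-1$, and in particular has locally finite $\cH^{2k-2}$ measure. More precisely, there are $J$-analytic sets
\[
\spt C=A_k\supset A_{k-1}=\Sing C\supset\cdots\supset A_0\supset A_{-1}=\emptyset ,
\]
with $A_q$ of dimension at most $q$, such that each $A_q\setminus A_{q-1}$ is an embedded almost complex submanifold of real dimension $2q$, possibly empty. The multiplicity of $C$ is locally constant on $A_k\setminus A_{k-1}$. These submanifolds are $C^{1,\gamma}$ for some $\gamma>0$, and they are smooth if $J$ is smooth.
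\end{Th}

The size bound is attained by $\{z_1z_2=0\}\subset\C^{k+1}$. The Lipschitz assumption is sharp on the H\"older scale, because of the known failure of unique continuation for rough structures (see \cite{Ro}). On $\C\times\{|w|<1\}$ let $J$ have the $(1,0)$-forms $dz$ and $dw-\frac12w\log^2|w|\,d\bar z$. This $J$ is $C^{0,\gamma}$ for every $\gamma<1$. Put $f(z)=e^{-1/\operatorname{Re}z}$ for $\operatorname{Re}z>0$, and $f=0$ elsewhere. The curves $w=0$ and $w=f(z)$ are $J$-holomorphic, and their sum is singular along a real line.

Theorem~\ref{th1} comes from a statement which needs no rectifiability. Fix a locally Lipschitz Hermitian metric $g$. For a closed positive $2k$-current $T$ put
\[
\nu(T,x)=\lim_{r\to0}(\pi r^2)^{-k}\,T(\one_{B}\,\om_x^k),\qquad E_c(T)=\{x\ ;\ \nu(T,x)\ge c\}.
\]
Here $B$ is the ball of center $x$ and radius $r$ for the constant metric $g(x)$ in a chart, and $\om_x$ is the K\"ahler form of that metric.

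\begin{Th}\label{th2}
If $T$ is a closed positive current of dimension $2k\ge2$ in $(M,J)$, then $E_c(T)$ is $J$-analytic of dimension at most $k$ for every $c>0$.
\end{Th}

For integrable $J$ this is Siu's theorem \cite{Siu}. It has the following consequence for maps.

\begin{Th}\label{th3}
Let $J$ be smooth, let $n\ge2$, and let $(M',J',\om')$ be a closed almost K\"ahler manifold. Suppose that $u\in W^{1,2}_{loc}(M,M')$ satisfies $du\circ J=J'\circ du$ almost everywhere and $d(u^*\om')=0$. Then the singular set of $u$ is $J$-analytic of dimension at most $n-2$. In particular it has locally finite $\cH^{2n-4}$ measure.
\end{Th}

The condition $d(u^*\om')=0$ holds when $u$ is locally a strong $W^{1,2}$ limit of smooth maps, which is the setting of \cite{RT1} and \cite{CR}.

Let us compare these results with earlier ones. For $k=1$, the locally symplectic case also follows from the work of Almgren and Chang \cite{Alm}, \cite{Ch}, and four-manifolds were treated in \cite{Ta} and \cite{RT1}. De Lellis, Spadaro and Spolaor \cite{DSS} removed the symplectic assumption by treating semicalibrated currents. For $k>1$, Bellettini \cite{Be} proved that tangent cones are unique, and Spolaor \cite{Sp} proved that $\dim\Sing C\le2k-2$. The strongest previous result is due to Minter, Parise, Skorobogatova and Spolaor \cite{MPSS}: the singular set is countably $(2k-2)$-rectifiable when the semicalibration is $C^{2,\gamma}$. This gives neither local finiteness of the measure nor a stratification. The latter cannot follow from minimality alone, since area minimizers can have fractal singular sets \cite{Liu}.

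For maps into projective varieties, Rivi\`ere and Tian \cite{RT1} settled the case $n=2$. Caniato \cite{Ca} recently proved countable $(2n-4)$-rectifiability for these targets, and he lists local finiteness and more general targets as open problems. In the direction of Theorem~\ref{th2}, Elkhadhra \cite{El} studied closed positive currents along sets already assumed to be stratified, and statements of Siu's type in dimension four are discussed in \cite{TWZZ}. We do not treat multiplicities of both signs, and we do not construct a proper desingularization of $C$.

The main difficulty is that a general $J$ has no holomorphic functions and no hypersurfaces. We work instead with closed $2$-forms whose $(2,0)$-part is dominated by their $(1,1)$-part. Products of such forms remain positive. To $T$ we attach a form of this kind on $M\times\C^*$. It is invariant under rotations of $\C^*$, and its moment map tends to $\nu(T,x)$. Averaging its symplectic reductions gives a potential which is large only where $\nu(T,\cdot)$ is large. An energy estimate for this potential splits off the top-dimensional part of $E_c(T)$ as an integral cycle. A second estimate produces a current of smaller dimension whose Lelong numbers detect the rest. We conclude by induction on the dimension. Neither Almgren's theory nor $L^2$ estimates for $\bar\p$ are used.

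Several steps have classical models. For integrable $J$, the form on $M\times\C^*$ corresponds to Skoda's potential \cite{Sk}, and its reduction to Kiselman's attenuation of singularities \cite{Kis}. Demailly \cite{De} used attenuated potentials to intersect currents. Proposition~\ref{pr-cut} is of Skoda--El Mir type. The mass bound in Section~\ref{s-drop} plays the role of the Oka inequality of Forn\ae ss and Sibony \cite{FS}, although we prove it by the method of De Giorgi and Moser. Fubini--Study forms on an almost complex blow-up were used in \cite{Be}. The appendix adapts an argument of G\aa rding \cite{Ga}.

Section~\ref{s-pre} contains the linear algebra and the assertion $\cP_q$ on which we induct. Sections~\ref{s-mom} and~\ref{s-pot} construct the moment map and the potential. The two estimates occupy Sections~\ref{s-cut} and~\ref{s-drop}. The theorems are deduced in Sections~\ref{s-ind} and~\ref{s-sing}.

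\section{Preliminaries}\label{s-pre}

{\bf Notations:} We follow \cite{Fe} and \cite{Si} for currents. The letter $K$ denotes constants depending only on $n$. The constants implied by $\lesssim$ and $O(\cdot)$ may also depend on the currents and on the levels $c,c',\delta$. They never depend on points, radii or truncation parameters.

\medskip\noindent
{\bf Nearly positive forms.} For a real $2$-form $\Om$ on a complex vector space $(V,J)$, put
\[
|X|_\Om^2=\Om(X,JX),\qquad \Om''(X,Y)=\tfrac12\big(\Om(X,Y)-\Om(JX,JY)\big).
\]
We call $\Om$ {\it $\ep$-positive} if $\Om(X,JX)\ge0$ and $|\Om''(X,Y)|\le\ep|X|_\Om|Y|_\Om$ for all $X,Y$. It is {\it strictly} so if moreover $|X|_\Om>0$ for $X\ne0$. The $\ep$-positive forms make up a closed convex cone, which is stable under complex linear pull-back. We write $\phi\prec\Om$ if $|\phi(X,Y)|\le|X|_\Om|Y|_\Om$ for all $X,Y$. If $\Om$ is $\ep$-positive and $\phi\prec\kappa\Om$ with $\kappa\le\frac12$, then $\Om+\phi$ is $2(\ep+\kappa)$-positive. For a $1$-form $a$ put $a^c=-a\circ J$, and put $d^cf=(df)^c$. The form $a\w a^c$ is $0$-positive, and
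\begin{equation}\label{cs0}
a\w b\prec s\,a\w a^c+s^{-1}\,b\w b^c\qquad(s>0).
\end{equation}

Let $\dim_\C V=n$. A $2q$-vector $\xi$ corresponds to the form $\Phi$ defined by $\Phi\w\phi=\langle\xi,\phi\rangle\,\mathrm{vol}$. We call $\xi$ {\it $\ep$-positive} if $\Phi$ lies in the closed convex cone generated by products of $n-q$ $\ep$-positive forms. Complex planes are $0$-positive. If $\xi$ and $\Om$ are $\ep$-positive, so is $\xi\res\Om$. Put $\ep_*=2^{-n-4}$.

\begin{Lm}\label{lm-alg}
Let $0<\ep\le\ep_*$ and let $\xi$ be an $\ep$-positive $2q$-vector of $V$.
\begin{itemize}
\item[i)] If $\Om_1,\dots,\Om_q$ are $\ep_*$-positive and $\phi_j\prec\Om_j$, then
\[
|\langle\xi,\phi_1\w\cdots\w\phi_q\rangle|\le K\langle\xi,\Om_1\w\cdots\w\Om_q\rangle .
\]
\item[ii)] If $\xi\ne0$ is simple, it spans a complex plane with its complex orientation.
\item[iii)] If $W$ is a complex vector space and $\Om$ is $\ep$-positive on $V\oplus W$, then the form $\phi(X,Y)=\langle\xi\w X\w Y,\Om^{q+1}\rangle$ is $2^{n+4}\ep$-positive on $W$.
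\end{itemize}
\end{Lm}
{\bf Proof.} i) The forms $\Om_j\pm\ep_*\phi_j$ are $2^{-n-2}$-positive. By Lemma~\ref{lm-A}, the $2^q$ numbers $\langle\xi,\bigwedge_j(\Om_j\pm\ep_*\phi_j)\rangle$ are nonnegative. Their sum is $2^q\langle\xi,\bigwedge\Om_j\rangle$. Their sum weighted by the product of the signs is $(2\ep_*)^q\langle\xi,\bigwedge\phi_j\rangle$.

ii) By i), $\langle\xi,h^q\rangle>0$ for every strictly $0$-positive $h$. Write the plane of $\xi$ as $\Pi=(\Pi\cap J\Pi)\oplus\Pi_1$. A complex basis of $\Pi\cap J\Pi$ and a real basis of $\Pi_1$ are together independent over $\C$. Take for $h$ the K\"ahler form of a Hermitian metric making them orthonormal. Then $\Pi_1$ lies in the kernel of $h|_\Pi$, so $\Pi_1=0$.

iii) By pull-back we may assume that $X,Y$ is the standard basis of $W=\C^2$. Put $E=2^{-n-4}/\ep$. For $s>0$ the forms
\[
\Xi=s\,dx_1\w dy_1+s^{-1}dx_2\w dy_2\pm E\operatorname{Re}(dz_1\w dz_2)
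\]
are $E$-positive. Lemma~\ref{lm-A} on $V\oplus W$ gives $\phi\w\Xi\ge0$. That is,
\[
s\,\phi(Y,JY)+s^{-1}\phi(X,JX)\pm2E\,\phi''(X,Y)\ge0 .
\]
Now optimize in $s$.\cqfd

An {\it $\ep$-cycle} is a closed current $\xi\|T\|$ of locally finite mass with $\xi$ $\ep$-positive almost everywhere. Closed positive currents are $\ep$-cycles for every $\ep>0$. The cones are closed and convex and vary continuously with $J$. Hence weak limits of $\ep$-cycles with locally bounded masses are $\ep$-cycles. For small $\ep$, an $\ep$-cycle of dimension $0$ is a nonnegative measure, and its Lelong numbers are its atoms.

\medskip\noindent
{\bf The local setting.} We take $0<\ep\le\ep_0$, where $\ep_0=\ep_0(n)$ is so small that all the multiples $K\ep$ met below are less than $\ep_*$. Given a point and $\eta>0$, we make a linear change of coordinates and a dilation, and rescale $g$. We may then work in $B_2\subset\C^n$ with currents of finite mass. We also have complex linear isometries $L(x):(T_xM,J,g)\to\C^n$ with
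\[
|L-\mathrm{id}|\le\eta,\qquad\operatorname{Lip}L\le\eta .
\]
We extend $L$ to $\C^n$ with the same bounds. We always take $\eta$ small compared with $\ep$. In particular the standard symplectic form $\om$, which is closed, is $\ep$-positive. Balls and norms are Euclidean.

For an $\ep$-cycle $S=\xi\|S\|$ of dimension $2q\ge2$ and a $1$-form $a$, put
\[
|a|_S^2=\langle\xi,a\w a^c\w\om^{q-1}\rangle .
\]
Lemma~\ref{lm-alg} i) and (\ref{cs0}) give
\begin{equation}\label{cs}
\begin{gathered}
|\xi|\le K\langle\xi,\om^q\rangle,\qquad |\xi\res a|\le K|a|_S,\\
|\langle\xi,a\w b\w\om^{q-1}\rangle|\le K|a|_S|b|_S .
\end{gathered}
\end{equation}
The last inequality persists if $\om$ is replaced, there and in the definition of $|\cdot|_S$, by any $\ep$-positive form.

Theorem~\ref{th2} is the case $S=T$, $\delta=c$ of the following assertion.
\begin{quote}
$\cP_q$: there is $\ep(q)>0$ with the following property. Let $T$ be a closed positive current of positive dimension, $S$ an $\ep(q)$-cycle of dimension $2q$, and $c,\delta>0$. Near any point there is a $J$-analytic set $A$ of dimension at most $q$ such that $E_c(T)\cap E_\delta(S)\subset A\subset E_c(T)$.
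\end{quote}

\section{Lelong numbers as limits of a moment map.}\label{s-mom}

For $x,y\in B_2$ and $\tau\in\C$ with $|\tau|\le1$, put $r=(|y-x|^2+|\tau|^2)^{1/2}$. Let $L_r$ be the mollification of $L$ at scale $r$. Where $r>0$, define the smooth map
\[
\Psi(x,y,\tau)=\big(L_r(x)(y-x),\,\tau\big)\in\C^{n+1}.
\]
We have $|L_r-L|\le K\eta r$, $|\nabla L_r|\le K\eta$ and $|\nabla^2L_r|\le K\eta/r$, where the derivatives are taken in $(x,r)$. Hence $|\Psi|$ is comparable to $r$, the first two derivatives of $\Psi$ are bounded, and
\begin{equation}\label{dbar}
\big|d\Psi-(L(y)dy-L(x)dx,\,d\tau)\big|\le K\eta r .
\end{equation}
Set
\[
\al=\frac{\im(\bar\Psi\cdot d\Psi)}{|\Psi|^2}+\im(\bar x\cdot dx+\bar y\cdot dy+\bar\tau\,d\tau),\qquad\Om=d\al .
\]
The differential of the first term is $[\Psi]^*\om_{FS}$, for a Fubini--Study form $\om_{FS}$ on $\C P^n$. Dividing (\ref{dbar}) by $|\Psi|$, we see that $d[\Psi]$ is within $K\eta$ of a complex linear map $\ell$. Let $h$ be the sum of $\ell^*\om_{FS}$ and twice the K\"ahler form of $g\oplus g\oplus|d\tau|^2$. Then $h$ is $0$-positive and $\Om-h\prec K\eta\,h$. Therefore $\Om$ {\it is $\ep$-positive}. This is the essential use of the Lipschitz condition. We also have
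\begin{equation}\label{ker}
|\al|\le K/r,\qquad|\Om|+r|\nabla\Om|\le K/r^2 .
\end{equation}

Write $\tau=te^{i\varphi}$. Freezing $x$ and $\tau\ne0$ gives smooth forms $\al_{x,t}$ and $\Om_{x,t}$ in the variable $y$. If $y\in B_t(x)$ and $X$ is a vector in the $y$-direction, then $|\ell X|\ge|X|/(Kt)$. Thus $\om\prec Kt^2\Om_{x,t}$ on $B_t(x)$. Lemma~\ref{lm-alg} i), Stokes' formula and (\ref{ker}) now give the following.

\begin{Lm}\label{lm-riesz}
Let $T$ be an $\ep$-cycle of dimension $2k\ge2$, let $0\le f\in C_c^\infty(B_2)$, and let $x\in B_2$, $0<t\le1$. Then
\begin{align*}
t^{-2k}\int_{B_t(x)}f\,d\|T\|&\le K\,T(f\,\Om_{x,t}^k)=-K\,T(df\w\al_{x,t}\w\Om_{x,t}^{k-1})\\
&\le K\int\frac{|df|_T}{(|y-x|+t)^{2k-1}}\,d\|T\|(y).
\end{align*}
\end{Lm}
Taking for $f$ a cut-off function, we obtain, for $t\le R$ and $B_R(x)\subset B_2$,
\begin{equation}\label{mono}
t^{-2k}\|T\|(B_t(x))\le KR^{-2k}\|T\|(B_R(x)).
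\end{equation}
In particular $\|T\|(B_t(x))\lesssim t^{2k}$ for $x\in\overline{B_1}$.

\begin{Prop}\label{pr-mom}
Let $T$ be an $\ep$-cycle of dimension $2k\ge2$. On $\overline{B_1}\times\{0<|\tau|\le1\}$ there are a smooth, closed, strictly $K\ep$-positive form $\Theta$ and a smooth bounded function $\mu(x,t)$, both invariant under $\p_\varphi$, such that $d\mu=-\Theta(\p_\varphi,\cdot)$ and:
\begin{itemize}
\item[i)] $\nu(T,x)$ exists, and $\mu(x,t)$ decreases to it as $t\downarrow0$;
\item[ii)] $|d_x\mu|\lesssim1/t$;
\item[iii)] $\mu(x,t)\lesssim t^{-2k}\|T\|(B_{Rt}(x))+R^{-2}+t^2$ for all $R\ge1$.
\end{itemize}
\end{Prop}
{\bf Proof.} Choose $0\le\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. Let $T_*$ denote integration in $y$ against $T$. It turns $(2k+j)$-forms compactly supported in $y$ into $j$-forms in $(x,\tau)$, and it commutes with $d$ because $T$ is closed. Put
\[
\tilde\al=T_*(\chi\,\al\w\Om^k)+N\im(\bar x\cdot dx+\bar\tau\,d\tau),\qquad\Theta=d\tilde\al,\qquad\mu=\tilde\al(\p_\varphi).
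\]
The form $T_*(\chi\Om^{k+1})$ is $K\ep$-positive by Lemma~\ref{lm-alg} iii). The form $T_*(d\chi\w\al\w\Om^k)$ is bounded, because $r\ge\frac12$ on the support of $d\chi$. So $\Theta$ is strictly $K\ep$-positive once $N$ is fixed large enough. Since $\tilde\al$ is invariant, $d\mu=-\Theta(\p_\varphi,\cdot)$. In particular $t\p_t\mu=|t\p_t|_\Theta^2>0$.

Let $m=\al(\p_\varphi)=t^2(|\Psi|^{-2}+1)$. The contraction of $\al\w\Om^k$ with $\p_\varphi$ is $m\Om^k+k\,\al\w dm\w\Om^{k-1}$. An integration by parts in $y$ gives
\begin{equation}\label{muf}
\mu=(k+1)\,T(\chi m\,\Om_{x,t}^k)+k\,T(m\,d\chi\w\al_{x,t}\w\Om_{x,t}^{k-1})+Nt^2 .
\end{equation}
The last two terms and their $x$-derivatives are $O(t^2)$. The first integrand is $O(t^2r^{-2k-2})$, and its $x$-derivative is $O(t^2r^{-2k-3})$. We sum over dyadic annuli using (\ref{mono}). This shows that $\mu$ is bounded and satisfies ii) and iii). It also shows that the region $|y-x|>Rt$ contributes $O(R^{-2})$.

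It remains to identify $\mu(x,0^+)$. Let $t_j\to0$, and push $T$ forward by $y\mapsto z=L(x)(y-x)/t_j$. By (\ref{mono}), a subsequence converges to an $\ep$-cycle $T_0$ in standard $\C^n$, and
\[
\nu_0(R)=(\pi R^2)^{-k}\,T_0(\one_{B_R}\om^k)
\]
is bounded. Put $\lambda=\im(\bar z\cdot dz)$, so that $d\lambda=2\om$. For $\sigma\ge0$ put $\theta_\sigma=d\big(\lambda/(|z|^2+\sigma^2)\big)$, which is $0$-positive. Since $\lambda\w\theta_\sigma^{k-1}=(|z|^2+\sigma^2)^{1-k}\lambda\w(d\lambda)^{k-1}$, Stokes' formula gives, for $\sigma>0$ and almost every $R$,
\[
T_0(\one_{B_R}\theta_\sigma^k)=(2\pi)^k\Big(\frac{R^2}{R^2+\sigma^2}\Big)^k\nu_0(R).
\]
The same computation on annuli with $\sigma=0$ shows that $\nu_0$ is nondecreasing.

For fixed $\sigma>0$ we pass to the limit in (\ref{muf}) with $t=\sigma t_j$. The forms converge locally uniformly in $z$, and the tails are uniformly small. Using the layer-cake formula we find
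\begin{align*}
\mu(x,0^+)&=(k+1)\,T_0\Big(\frac{\sigma^2}{|z|^2+\sigma^2}\,\theta_\sigma^k\Big)\\
&=(2\pi)^k(k+1)\int_0^1(1-v)^k\,\nu_0\Big(\sigma\sqrt{(1-v)/v}\Big)\,dv .
\end{align*}
Letting $\sigma\to0$ and $\sigma\to\infty$, we see that $\nu_0$ is the constant $(2\pi)^{-k}\mu(x,0^+)$. This holds for every subsequential limit $T_0$, and then $\|T_0\|$ charges no sphere centered at $0$. Hence $\nu(T,x)$ exists and equals this constant. We finish by dividing $\Theta$ and $\mu$ by $(2\pi)^k$.\cqfd

The proof shows that $\nu(T,x)$ is the constant mass ratio of every tangent current, so it does not depend on the chart. By i) it is upper semicontinuous, so $E_c(T)$ is closed. By (\ref{cs}) and (\ref{mono}),
\begin{equation}\label{dens}
\begin{gathered}
\limsup_{t\to0}\,t^{-2k}\|T\|(B_t(x))\le K\nu(T,x),\\
\nu(T,x)\le KR^{-2k}\|T\|(B_R(x))\qquad\mbox{if }B_R(x)\subset B_2 .
\end{gathered}
\end{equation}
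In particular $\cH^{2k}\res E_c(T)\lesssim\|T\|$.

\section{The truncated potential.}\label{s-pot}

\begin{Prop}\label{pr-pot}
Let $T$ be an $\ep$-cycle of dimension $2k\ge2$ and let $c>0$. For $0<\rho<1$ there are a smooth function $U_\rho\ge1$ and a smooth $1$-form $\Lambda_\rho$ on $\overline{B_1}$ with the following properties. For some $N_0$ independent of $\rho$, the form $P_\rho=N_0\om-d\Lambda_\rho$ is $K\ep$-positive, and
\begin{equation}\label{key}
|(\Lambda_\rho-d^cU_\rho)(X)|\le K\ep\,U_\rho^{1/2}\,|X|_{P_\rho}.
\end{equation}
Moreover:
\begin{itemize}
\item[i)] As $\rho\downarrow0$, $U_\rho$ increases to a function $U_0$. It is finite where $\nu(T,\cdot)<c$ and infinite where $\nu(T,\cdot)>c$.
\item[ii)] For $c'>c$ there is $\kappa\in(0,\frac14)$ such that $U_\rho\ge\kappa\log(1/\rho)$ on $B_{\kappa\rho}(x)$ for all $x\in E_{c'}(T)\cap B_{3/4}$.
\item[iii)] Let $N$ be large, independently of $\rho$. If $x\in B_{3/4}$ and $U_\rho(x)>N$, there is $t\le1/N$ such that $U_\rho>N/2$ on $B_t(x)$ and $\|T\|(B_t(x))\gtrsim t^{2k}$.
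\end{itemize}
\end{Prop}
{\bf Proof.} Put $s=\log t$, so that $J\p_s=\p_\varphi$. By Proposition~\ref{pr-mom} we can write
\[
\Theta=\Theta_s+ds\w\beta+d\mu\w d\varphi ,
\]
where $\Theta_s$ and $\beta$ are forms in $x$ depending on $s$. Since $\Theta$ is closed, $\p_s\Theta_s=d_x\beta$. The form $\Theta_s$ is a restriction of $\Theta$, so it is $K\ep$-positive. By Lemma~\ref{lm-alg} iii), with $V=\C$, the same is true of
\[
\Gamma_s=\tfrac12\Theta^2(\p_s,\p_\varphi,\cdot,\cdot)=(\p_s\mu)\,\Theta_s-d_x\mu\w\beta .
\]

Let $X$ be a vector in the $x$-direction. Add to it a vector of $\C\,\p_s$ so as to obtain $\tilde X$ orthogonal to $\C\,\p_s$ for the Hermitian metric $|\cdot|_\Theta$. Expanding the Pfaffian gives
\[
|X|_{\Gamma_s}^2=|\p_s|_\Theta^2|\tilde X|_\Theta^2+\Theta''(\p_s,\tilde X)^2+\Theta''(\p_s,J\tilde X)^2 .
\]
The form $\Theta''$ vanishes on complex lines. Hence
\begin{equation}\label{red}
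|(\beta-d_x^c\mu)(X)|=2|\Theta''(\p_s,X)|=2|\Theta''(\p_s,\tilde X)|\le K\ep\,|X|_{\Gamma_s}.
\end{equation}

Let $D=1+4\sup|\mu|$. Put $G(v)=e^{-D/(v-c)}$ for $v>c$, and $G(v)=0$ for $v\le c$. On the range of $\mu$ we have $G'\ge0$, $G''\ge0$ and $G'^2\le2GG''$. Define
\[
U_\rho=1+\int_{\log\rho}^0G(\mu)\,ds,\qquad\Lambda_\rho=\int_{\log\rho}^0G'(\mu)\,\beta\,ds .
\]
Using $d_x\beta=\p_s\Theta_s$ and integrating by parts in $s$, we obtain
\[
P_\rho=\int_{\log\rho}^0G''(\mu)\,\Gamma_s\,ds+\big[G'(\mu)\Theta_s\big]_{s=\log\rho}+\Big(N_0\om-\big[G'(\mu)\Theta_s\big]_{s=0}\Big).
\]
For large $N_0$ all three terms are $K\ep$-positive. By (\ref{red}),
\begin{align*}
|(\Lambda_\rho-d^cU_\rho)(X)|&\le K\ep\int G'(\mu)\,|X|_{\Gamma_s}\,ds\\
&\le K\ep\Big(2\int G(\mu)\,ds\Big)^{1/2}\Big(\int G''(\mu)\,|X|_{\Gamma_s}^2\,ds\Big)^{1/2}.
\end{align*}
This proves (\ref{key}).

Property i) follows from Proposition~\ref{pr-mom} i). For ii), take $\kappa$ small. Proposition~\ref{pr-mom} ii) then gives $\mu(x',t)\ge(c+c')/2$ whenever $|x'-x|\le\kappa\rho$ and $t\ge\rho$.

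For iii), let $t_0$ be the least $t\in[\rho,1]$ with $\mu(x,t)\ge c$. Since $G\le1$, we have $t_0\le e^{1-N}$. By Proposition~\ref{pr-mom} iii), there is a fixed $R$ such that $\|T\|(B_{Rt_0}(x))\gtrsim t_0^{2k}$ for all large $N$. For $x'\in B_{Rt_0}(x)$, Proposition~\ref{pr-mom} ii) gives
\[
U_\rho(x')\ge1+\int_{t_0}^1G(\mu(x',t))\,\frac{dt}{t}\ge U_\rho(x)-O\Big(\int_{t_0}^1\frac{Rt_0}{t^2}\,dt\Big)\ge N-O(R).
\]
So $t=Rt_0$ has the required properties.\cqfd

\section{Cutting a cycle along a level set.}\label{s-cut}

Keep $T$ and $c$ as in Proposition~\ref{pr-pot}, and drop the index $\rho$. Let $S=\xi\|S\|$ be an $\ep$-cycle of dimension $2q\ge2$. In this section and the next, integrals are taken with respect to $\|S\|$. Put
\[
b=\Lambda-d^cU,\qquad e=\langle\xi,P\w\om^{q-1}\rangle\ge0 .
\]
By (\ref{key}) and Lemma~\ref{lm-alg} i),
\begin{equation}\label{berr}
|b|_S\le K\ep\,(Ue)^{1/2},\qquad|\Lambda|_S\le K\big(|dU|_S+(Ue)^{1/2}\big).
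\end{equation}
Since $S$ is closed, every $f\in C_c^\infty(B_1)$ satisfies
\begin{equation}\label{ibp}
\int fe=N_0\,S(f\,\om\w\om^{q-1})+S(df\w\Lambda\w\om^{q-1}).
\end{equation}

\begin{Lm}\label{lm-cac}
Let $F>0$ be smooth on $[1,\infty)$, with $\gamma F(v)\le-vF'(v)\le2F(v)$ for some $\gamma>0$. For $0\le h\in C_c^\infty(B_1)$ we have, with a constant depending on $F$ only through $\gamma$,
\[
\int h^2\,\frac{F(U)}{U}\,|dU|_S^2\lesssim\int(h^2+|dh|^2)\,F(U)\,U .
\]
\end{Lm}
{\bf Proof.} Take $f=h^2F(U)$ in (\ref{ibp}). By (\ref{cs}) and (\ref{berr}),
\begin{align*}
\int h^2\big(Fe+|F'||dU|_S^2\big)\le{}&KN_0\int h^2F+K\int h|dh|\,F\,\big(|dU|_S+(Ue)^{1/2}\big)\\
&+K\ep\int h^2|F'|\,|dU|_S\,(Ue)^{1/2}.
\end{align*}
Since $U|F'|\le2F$, the last term is at most half of the left side when $\ep_0(n)$ is small. Since $F/U\le|F'|/\gamma$, the middle term is at most a quarter of the left side plus a multiple of $\int|dh|^2FU$. Finally $F\le FU$.\cqfd

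\begin{Prop}\label{pr-cut}
If $T$ and $S$ are $\ep$-cycles of positive dimensions and $c>0$, then $\one_{E_c(T)}S$ is an $\ep$-cycle.
\end{Prop}
{\bf Proof.} Only closedness has to be checked, and this is a local question. Lemma~\ref{lm-cac} with $F(v)=1/v$ bounds $|d\log U_\rho|_S$ in $L^2_{loc}(\|S\|)$, uniformly in $\rho$. Let $\psi$ be smooth, with $\psi(0)=1$ and $\psi=0$ on $[1,\infty)$. By (\ref{cs}), the boundary of $\psi(N^{-1}\log U_\rho)\,S$ has local mass $O(1/N)$. Letting $\rho\to0$ and then $N\to\infty$ shows that $\one_{\{U_0<\infty\}}S$ is closed. Hence so is $\one_{\{U_0=\infty\}}S$.

Apply this with levels $c''\uparrow c$ in place of $c$. By Proposition~\ref{pr-pot} i), the corresponding functions $\one_{\{U_0=\infty\}}$ converge pointwise to $\one_{E_c(T)}$.\cqfd

\begin{Lm}\label{lm-rect}
Let $S$ be an $\ep$-cycle of dimension $2q\ge2$ and let $\delta>0$. Then $Z=\nu(S,\cdot)^{-1}\one_{E_\delta(S)}S$ is an almost complex integral cycle of multiplicity one.
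\end{Lm}
{\bf Proof.} Write $E_v=E_v(S)$. We have
\[
Z=\delta^{-1}\one_{E_\delta}S-\int_\delta^\infty v^{-2}\,\one_{E_v}S\,dv ,
\]
so $Z$ is closed by Proposition~\ref{pr-cut}. The closed current $\one_{E_\delta}S$ has positive $2q$-density almost everywhere, by (\ref{dens}) and the Lebesgue--Besicovitch theorem. A locally normal current with this property is rectifiable with real multiplicity \cite[Theorem 32.1]{Si}. By Lemma~\ref{lm-alg} ii), its tangent planes are complex and positively oriented. At almost every point of $E_\delta$, the blow-up of $S$ is the tangent plane times the multiplicity. So the multiplicity equals $\nu(S,\cdot)$.\cqfd

For any almost complex integral cycle $Z$, the Lelong number equals the multiplicity almost everywhere. By upper semicontinuity,
\begin{equation}\label{spt}
\spt Z=E_1(Z).
\end{equation}

\section{Lowering the dimension.}\label{s-drop}

\begin{Prop}\label{pr-drop}
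There is $K_0=K_0(n)\ge1$ such that the following holds when $K_0\ep\le\ep_0$. Let $T$ and $S$ be $\ep$-cycles of positive dimensions in $B_2$, with $\dim S=2q$. Let $0<c<c'$ and $\delta>0$. Assume that $\|S\|(E_c(T))=0$, and that
\begin{center}
either a) $S=T$, or b) $S$ is an almost complex integral cycle.
\end{center}
Then there are a $K_0\ep$-cycle $S'$ of dimension $2q-2$ in $B_{1/4}$ and a number $\delta'>0$ such that
\[
E_{c'}(T)\cap E_\delta(S)\cap B_{1/8}\subset E_{\delta'}(S').
\]
\end{Prop}
{\bf Proof.} We use the potentials of $T$ at level $c$. The current $S'$ will be a limit of the $K_0\ep$-cycles $S_\rho=S\res P_\rho$. All estimates are uniform in $\rho$.

\medskip\noindent
{\it Step 1: $\int_{B_{1/2}}U^{1+2\gamma}\lesssim1$ for some $\gamma\in(0,1)$.}

Let $N$ be large and let $x\in\spt S\cap B_{3/4}$ satisfy $U(x)>N$. Then there is $t\le1/N$ with
\begin{equation}\label{D}
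U>N/2\ \mbox{ on }B_t(x),\qquad\|S\|(B_t(x))\gtrsim t^{2q}.
\end{equation}
In case a) this is Proposition~\ref{pr-pot} iii). In case b) any small $t$ will do, by (\ref{dens}), (\ref{spt}) and the continuity of $U$.

By (\ref{mono}), the kernel $|x-y|^{1-2q}$ is bounded in $L^p(\|S\|\res B_1)$ in each variable, uniformly in the other, for $p<2q/(2q-1)$. By Young's inequality, the associated integral operator $I$ maps $L^2(\|S\|\res B_1)$ to $L^{2\vartheta}(\|S\|\res B_1)$ for some $\vartheta>1$. Fix $1/\vartheta<a'<a<1$ and put
\[
\Phi(R,N)=\int_{B_R}\min(1,U/N)^a .
\]
Let $\frac12\le R<R'\le\frac34$, with $R'-R\ge2/N$. Choose a cut-off function $h$ supported in $B_{R'}$, equal to $1$ on $B_{(R+R')/2}$, with $|dh|\lesssim(R'-R)^{-1}$. Put
\[
f(v)=\Big(\frac{v}{v+N}\Big)^{a/2},\qquad F(v)=\frac{N\,f(v)^2}{v(v+N)} .
\]
Then $(1-a)F\le-vF'\le2F$, $f'^2\le F/v$ and $vF\le f^2\le\min(1,v/N)^a$. Lemma~\ref{lm-cac} gives
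\[
\int|d(hf(U))|_S^2\lesssim(R'-R)^{-2}\,\Phi(R',N).
\]
By (\ref{D}) and Lemma~\ref{lm-riesz}, $I\big(|d(hf(U))|_S\big)\gtrsim1$ at every point of $\spt S\cap B_R\cap\{U>N\}$. Chebyshev's inequality yields
\begin{equation}\label{lev}
\|S\|(B_R\cap\{U>N\})\lesssim\big((R'-R)^{-2}\,\Phi(R',N)\big)^\vartheta .
\end{equation}

Take $N_j=2^jN_*$ with $N_*$ large, $R_j=\frac12+\frac1{4(j+1)}$, and $\Phi_j=\Phi(R_j,N_j)$. Since
\[
\min(1,U/2N)^a\le2^{-a}\min(1,U/N)^a+\one_{\{U>N\}},
\]
inequality (\ref{lev}) gives
\[
\Phi_{j+1}\le2^{-a}\Phi_j+K_*\big((j+1)^4\Phi_j\big)^\vartheta ,
\]
with $K_*$ independent of $\rho$ and $N_*$. Choose $\phi_0>0$ so small that, for all $j\ge0$,
\[
K_*(j+1)^{4\vartheta}\big(\phi_0\,2^{-a'j}\big)^{\vartheta-1}\le2^{-a'}-2^{-a}.
\]
We have $U\le U_0$, and $U_0$ is finite $\|S\|$-almost everywhere because $\|S\|(E_c(T))=0$. By dominated convergence we can fix $N_*$ so that $\Phi_0\le\phi_0$ for every $\rho$. Induction then gives $\Phi_j\le\phi_02^{-a'j}$. By (\ref{lev}),
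\[
\|S\|(B_{1/2}\cap\{U>N_j\})\lesssim(j+1)^{4\vartheta}\,2^{-a'\vartheta j}.
\]
Since $a'\vartheta>1$, Step 1 follows.

\medskip\noindent
{\it Step 2: the mass bound.}

Lemma~\ref{lm-cac} with $F(v)=v^{-\gamma}$ gives $\int_{B_{3/8}}U^{-1-\gamma}|dU|_S^2\lesssim1$. Together with Step 1, this gives $\int_{B_{3/8}}|dU|_S\lesssim1$. Let $h$ be a cut-off function supported in $B_{3/8}$ and equal to $1$ on $B_{1/4}$. Then (\ref{ibp}) and (\ref{berr}) give
\[
\int h^2e\lesssim1+\int|dh|\,|dU|_S+\Big(\int|dh|^2U\Big)^{1/2}\Big(\int h^2e\Big)^{1/2}.
\]
Hence $\|S_\rho\|(B_{1/4})\le K\int_{B_{1/4}}e\lesssim1$. We let $S'$ be the weak limit of $S_\rho$ along a sequence $\rho\to0$.

By (\ref{berr}), on $B_{1/4}$ the function $U+|\Lambda|_S$ is at most $U^{(1+\gamma)/2}$ times a function bounded in $L^2$. Also $\min(1,U/N)\le(U/N)^{\gamma/2}$. Hence Step 1 and the Cauchy--Schwarz inequality give
\begin{equation}\label{ui}
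\int_{B_{1/4}}\min(U,N)\,\big(U+|\Lambda|_S\big)\lesssim N^{1-\gamma/2}.
\end{equation}

\medskip\noindent
{\it Step 3: the Lelong numbers of $S'$.}

Fix $x\in E_{c'}(T)\cap E_\delta(S)\cap B_{1/8}$ and $0<R<\frac18$. Let $h$ be a cut-off function supported in $B_R(x)$, equal to $1$ on $B_{R/2}(x)$, with $|dh|\le K/R$. Write $\al=\al_{x,\rho}$ and $\Om=\Om_{x,\rho}$. Put $N=\kappa\log(1/\rho)$, with $\kappa$ from Proposition~\ref{pr-pot} ii). The symbol $o(\cdot)$ refers to $\rho\to0$ with $R$ fixed.

Define $|\cdot|_*$ and $e_*$ like $|\cdot|_S$ and $e$, but with $\Om^{q-1}$ in place of $\om^{q-1}$. Then (\ref{berr}) and (\ref{ibp}) hold with the same replacement. Put
\[
H=\int h^2e_*=S_\rho(h^2\Om^{q-1}).
\]
If $q\ge2$, then $H=-S_\rho\big(d(h^2)\w\al\w\Om^{q-2}\big)$. So (\ref{ker}) gives
\begin{equation}\label{Hup}
H\le KR^{2-2q}\,\|S_\rho\|(B_R(x)),
\end{equation}
and this is obvious if $q=1$. We now bound $H$ from below.

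Let $w=UN/(U+N)$ and let $w'=N^2/(U+N)^2$ be its derivative in $U$. Then $w\le\min(U,N)$, $w'\le1$ and $Uw'\le N$. Use $f=h^2w$ in (\ref{ibp}). The term containing $N_0$ is nonnegative, so
\[
\int h^2w'|dU|_*^2\le NH+K\int h^2w'\,|dU|_*\,(Ue_*)^{1/2}+\big|S\big(w\,d(h^2)\w\Lambda\w\Om^{q-1}\big)\big| .
\]
The middle term on the right is at most half of the left side plus $KNH$. On the support of $dh$ we have $|\Om|\le K/R^2$, so the last term is $o(N)$ by (\ref{ui}). For the same reason $\int|dh|_*^2w^2=o(N)$. Therefore the function $\zeta=hw/N$ satisfies
\begin{equation}\label{cap}
\int|d\zeta|_*^2\lesssim\frac{H+o(1)}{N}.
\end{equation}

For small $\rho$, Proposition~\ref{pr-pot} ii) gives $\zeta\ge\frac12$ on $B_{\kappa\rho}(x)$. By (\ref{dens}), $\|S\|(B_{\kappa\rho}(x))\gtrsim\rho^{2q}$. Lemma~\ref{lm-riesz} with $t=\rho$ and (\ref{cs}) give
\[
1\lesssim-S(d\zeta\w\al\w\Om^{q-1})\le K\Big(\int|d\zeta|_*^2\Big)^{1/2}\Big(\int_{B_R(x)}|\al|_*^2\Big)^{1/2}.
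\]
By (\ref{ker}), $|\al|_*^2\le K(|y-x|+\rho)^{-2q}$. By (\ref{mono}), the last integral is therefore $O(\log(1/\rho))=O(N)$. Comparing with (\ref{cap}), we get $1\lesssim H+o(1)$.

The measures $S_\rho\res\om^{q-1}$ are nonnegative and comparable to $\|S_\rho\|$, and they converge to $S'\res\om^{q-1}$. Hence (\ref{Hup}) gives $\|S'\|(\overline{B_R(x)})\gtrsim R^{2q-2}$, with a constant independent of $x$ and $R$. By (\ref{dens}), or directly if $q=1$, we conclude that $\nu(S',x)\ge\delta'>0$.\cqfd

\section{The induction on the dimension.}\label{s-ind}

{\bf Proof of Theorem~\ref{th2}.} Assertion $\cP_0$ holds with $\ep(0)=\ep_0$, since a locally finite measure has locally finitely many atoms of size at least $\delta$. Assume $\cP_{q-1}$ and put $\ep(q)=\ep(q-1)/K_0$. Let $T,S,c,\delta$ be as in $\cP_q$. We work near a point $x_0$ and shrink the neighborhood as needed. Put
\begin{gather*}
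Y=E_{\delta/2}(S),\qquad Z=\nu(S,\cdot)^{-1}\one_YS,\qquad Q=S-\one_YS,\\
Z_1=\one_{E_c(T)}Z,\qquad Z_2=Z-Z_1 .
\end{gather*}
By Proposition~\ref{pr-cut} and Lemma~\ref{lm-rect}, $Q$ is an $\ep(q)$-cycle, and $Z_1,Z_2$ are almost complex integral cycles. Also $\spt Z_1\subset E_c(T)$. Outside $\spt Z$ we have $S=Q$, so
\begin{equation}\label{split}
E_\delta(S)\subset\spt Z_1\cup\spt Z_2\cup E_\delta(Q).
\end{equation}

Since $\nu(Q,\cdot)\le\nu(S,\cdot)$, the set $E_{\delta/2}(Q)$ lies in $Y$ and is $\|Q\|$-null. So case a) of Proposition~\ref{pr-drop} applies to $Q$, with the levels $\delta/2<\delta$.

For $c''<c$, the current $\one_{E_{c''}(T)}Z_2$ is an almost complex integral cycle. Its mass in a fixed ball about $x_0$ tends to $0$ as $c''\uparrow c$. By (\ref{dens}) and (\ref{spt}), it vanishes in a smaller ball for some $c''<c$. So case b) applies to $T$ and $Z_2$, with the levels $c''<c$ and $\delta=1$.

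Let $S'$ be the sum of the two currents so obtained. It is an $\ep(q-1)$-cycle of dimension $2q-2$, and near $x_0$, for some $\delta'>0$,
\[
E_\delta(Q)\cup\big(\spt Z_2\cap E_c(T)\big)\subset E_{\delta'}(S').
\]
Let $A'$ be the set given by $\cP_{q-1}$ for $S'$ and $\delta'$. By (\ref{split}), the set $A=\spt Z_1\cup A'$ satisfies $\cP_q$. Taking $q=k$, $S=T$ and $\delta=c$ proves the theorem.\cqfd

\begin{Rm}
{\rm The intersection of two $J$-analytic sets is $J$-analytic. Indeed, let $S$ and $T$ be almost complex integral cycles with $\dim S=2q$, and take $c=\delta=1$ above. Then
\[
\spt S\cap\spt T=\spt Z_1\cup(A'\cap\spt Z_2),
\]
where $A'$ has dimension at most $q-1$, and we conclude by induction on $q$. Zhang \cite{Zh} proved a result of this kind for a four-dimensional subvariety and a submanifold of codimension two.}
\end{Rm}

\section{The singular sets of cycles and of maps.}\label{s-sing}

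\begin{Lm}\label{lm-reg}
Let $Z$ be an almost complex integral cycle of dimension $2k\ge2$. Let $x\in\spt Z$ satisfy $\nu(Z,x)<2$. Then near $x$, $Z$ is a $C^{1,\gamma}$ submanifold with multiplicity one. It is smooth if $J$ is smooth.
\end{Lm}
{\bf Proof.} By Federer--Fleming compactness, a tangent current $T_0$ at $x$ is a positive integral cycle in $\C^n$. It is therefore a holomorphic chain \cite{Ki}, and its Lelong numbers are integers \cite{Th}. By the proof of Proposition~\ref{pr-mom}, its mass ratio about $0$ is the constant $\nu(Z,x)$, which must be $1$. So $T_0$ is a plane of multiplicity one.

We use two known results. First, a compact manifold with a H\"older continuous metric has a $C^{1,\beta}$ isometric embedding into some $\R^N$, for some $\beta>0$ \cite{Ka}. Second, let $Z'$ be an integer rectifiable cycle in an open subset of $\R^N$. Suppose that
\begin{equation}\label{amin}
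\mathbf M(Z'\res E)\le(1+O(r^\beta))\,\mathbf M(Z'\res E+X)
\end{equation}
whenever $E$ is a compact subset of a ball of small radius $r$ and $X$ is an integral cycle supported in $E$. Then $Z'$ is a $C^{1,\gamma}$ submanifold of multiplicity one near each point where a plane of multiplicity one is a tangent cone \cite{Bo}, \cite{DS}.

Extend $g$ from a neighborhood of $x$ to a Lipschitz metric on a torus. Embed this torus isometrically, and let $Z'$ be the image of $Z$. Given $y\in\spt Z'$, extend $\om_y^k/k!$ to a constant form $\phi$ on $\R^N$ by orthogonal projection onto the tangent space of the torus at $y$. By Wirtinger's inequality $\phi$ has comass one. It equals $1-O(r^\beta)$ on the tangent planes of $Z'$ in $B_r(y)$. Since $X(\phi)=0$, we obtain (\ref{amin}), and the $C^{1,\gamma}$ regularity follows.

If $J$ is smooth, write the submanifold as a graph over its tangent plane. The graph solves a small perturbation of the Cauchy--Riemann system with smooth coefficients, so it is smooth by elliptic regularity.\cqfd

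\noindent{\bf Proof of Theorem~\ref{th1}.} By Lemma~\ref{lm-rect} with $\delta=1$, the current $Z=\nu(C,\cdot)^{-1}C$ is an almost complex integral cycle of multiplicity one, with the same support as $C$. By Lemma~\ref{lm-reg}, $\spt C\setminus E_2(Z)$ is an almost complex submanifold. The multiplicity of $C$ is locally constant on it by the constancy theorem. Conversely, $\nu(Z,\cdot)=1$ at the regular points of $C$. Thus
\[
\Sing C=E_2(Z),
\]
and this set is $J$-analytic by Theorem~\ref{th2}. It is $\|Z\|$-null, hence $\cH^{2k}$-null by (\ref{dens}). So it contains no nonzero cycle of dimension $2k$ or more, and it has dimension at most $k-1$. Its $\cH^{2k-2}$ measure is locally finite by (\ref{dens}) and (\ref{spt}).

It remains to stratify. Let $A_q$ be $J$-analytic of dimension at most $q\ge1$. Let $A_{q-1}$ be the set of its points near which it is not a $2q$-dimensional $C^1$ almost complex submanifold. Locally, write $A_q=\spt Z\cup\bigcup_i\spt Z_i$, where now $Z$ is the sum of the cycles of dimension $2q$ and the $Z_i$ have smaller dimension. The constancy theorem gives
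\[
A_{q-1}=\Sing Z\cup\bigcup_i\spt\big(\one_{M\setminus\spt Z}\,Z_i\big).
\]
The currents on the right are almost complex integral cycles, by (\ref{spt}) and Proposition~\ref{pr-cut} (this is trivial in dimension $0$). By the first part of the proof, $A_{q-1}$ is therefore $J$-analytic of dimension at most $q-1$. Moreover $A_q\setminus A_{q-1}$ lies locally in the regular part of $Z$, so it has the stated regularity. We iterate, starting from $A_k=\spt C$. The last set $A_0$ is discrete.\cqfd

\noindent{\bf Proof of Theorem~\ref{th3}.} The formula $T(\phi)=\int u^*\om'\w\phi$ defines a closed current of dimension $2n-2$. It is positive because $du$ is complex linear, and $\|T\|$ is comparable to $|du|^2\,d\mathrm{vol}$.

Wang's small energy theorem \cite{Wa} (see also \cite{Ca}) provides $\delta_0>0$, uniform on compact sets, with the following property. If $t^{2-2n}\int_{B_t(y)}|du|^2\le\delta_0$ for all balls $B_t(y)$ in a neighborhood of $x$, then $u$ is smooth near $x$. By (\ref{dens}) and (\ref{mono}), this condition holds whenever $\nu(T,x)<\delta$, for a locally uniform $\delta>0$. At regular points $\nu(T,\cdot)=0$. Thus locally $\Sing u=E_\delta(T)$, which is $J$-analytic by Theorem~\ref{th2}.

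This set has Lebesgue measure zero. It is therefore $\|T\|$-null, and hence $\cH^{2n-2}$-null by (\ref{dens}). So it has dimension at most $n-2$.\cqfd

\appendix
\section{Appendix}

\begin{Lma}\label{lm-A}
Let $0<\ep\le2^{-N-2}$ and $E=2^{-N-2}/\ep$. On $V=\C^N$, let $\Om_1,\dots,\Om_{N-1}$ be $\ep$-positive and let $\Xi$ be $E$-positive. Then $\Om_1\w\cdots\w\Om_{N-1}\w\Xi$ is a nonnegative multiple of the volume form.
\end{Lma}
{\bf Proof.} By approximation we may assume that all the forms are strictly positive. For a complex-valued $2$-form $\Xi$ and $0\ne Z\in V\otimes_\R\C$, put $q_\Xi(Z)=\Xi(Z,J\bar Z)$. For a real form $\Om$,
\[
q_\Om(X+iY)=|X|_\Om^2+|Y|_\Om^2-2i\,\Om''(X,JY).
\]
So $|\arg q_\Om|\le\arctan\ep<\ep$ if $\Om$ is strictly $\ep$-positive. Say that $\Xi$ has {\it aperture} $a\le\pi$ if $q_\Xi$ takes its values in an open sector with vertex $0$ and angle $a$.

Put $a_j=\pi-(2^{j+1}-2)\ep$. We claim that, for $0\le j\le N-1$,
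\[
\Om_1\w\cdots\w\Om_j\w\Xi^{N-j}\ne0\qquad\mbox{whenever $\Xi$ has aperture }a_j .
\]
For $j=0$ this holds because $q_\Xi$ does not vanish, so that $\Xi$ is nondegenerate.

Assume the claim for $j$, and let $\Xi$ have aperture $a_{j+1}$. After multiplying $\Xi$ by a unit complex number, we have $|\arg q_\Xi|<a_{j+1}/2$. If $\operatorname{Re}\zeta\ge0$, then $\Xi+\zeta\Om_{j+1}$ has aperture $a_{j+1}/2+\pi/2+\ep=a_j$. Hence all the roots $\zeta_i$ of the polynomial
\[
p(\zeta)=\Om_1\w\cdots\w\Om_j\w(\Xi+\zeta\Om_{j+1})^{N-j}/\mathrm{vol}
\]
have negative real part. Its degree is $N-j\ge1$, by the claim applied to $\Om_{j+1}$ in place of $\Xi$. Therefore $p'(0)=-p(0)\sum_i\zeta_i^{-1}\ne0$. This is the claim for $j+1$.

A strictly $E$-positive real form $\Xi$ satisfies
\[
|\arg q_\Xi|\le\frac\pi2-\arctan(2^{N+2}\ep)<\frac{a_{N-1}}2 .
\]
So the product in the lemma never vanishes on the convex set of admissible $N$-tuples of strictly positive forms. It is positive at $(\om,\dots,\om)$, and hence everywhere on that set.\cqfd

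\end{document}
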